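\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\bd}{\mathbf d}
\newcommand{\sA}{\mathsf A}
\newcommand{\sL}{\mathsf L}
\newcommand{\sU}{\mathsf U}
\newcommand{\sr}{\mathsf r}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Spectral networks for all but countably many angles,\\ and exact WKB analysis in higher rank}
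\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that spectral networks exist for every reduced spectral curve and all but countably many angles, with an exponential bound on their size. We deduce that non-abelianization converges. For simple turning points, we prove that the network governs the Borel summation of WKB solutions in every rank.
\end{abstract}

\section{Introduction}
Let $C$ be a compact Riemann surface, and consider a linear differential equation on $C$ with a small parameter $\hbar$. In the second order case, its formal WKB solutions are Borel summable away from the critical trajectories of a quadratic differential. This goes back to Voros \cite{V} and Koike--Sch\"afke; see \cite{Ni}. In higher order, trajectories collide and create new ones \cite{BNR}. The resulting object is the Stokes graph, or the spectral network of Gaiotto--Moore--Neitzke \cite{GMN}. It depends on an angle $\theta$ and may be dense in $C$.

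Kuwagaki \cite{Ku} proved that, for strongly GMN spectral curves, an unobstructed Stokes graph exists for a dense set of angles. Casals--Nho \cite[Theorem 1(ii)]{CN} obtained a countable intersection of open dense sets of angles, for curves with $O(-1)$ ends. Neither statement gives a set of positive measure or a rate of growth. Kuwagaki also posed two conjectures: that non-abelianization converges, and that the graph controls the Borel transforms of WKB solutions.

Our first theorem has no hypothesis on the poles, the ramification or the singularities of the curve. An \emph{obstruction} is a Stokes tree which runs into a turning point or a pole with finite mass, or a cyclic collision of Stokes trees. An angle without obstructions is \emph{regular}. Such an angle is unobstructed in the sense of \cite{Ku}. A tree is \emph{rigid} if its vertices are actual crossings, not overlaps. See Section~\ref{sec:graph} for the definitions.

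\begin{theorem}\label{thm:A}
For every reduced spectral curve there are constants $A,r$ such that the following hold for all $E>0$.
\begin{enumerate}
\item At most $A(1+E)^r$ angles have an obstruction of mass $\le E$. In particular, all but countably many angles are regular.
\item At every angle, a rigid Stokes tree of mass $\le E$ has at most $A(1+E)$ vertices. Up to the length of the root edge, there are at most $e^{A(1+E)}$ such trees.
\end{enumerate}
Exponential growth occurs in every rank $K\ge3$.
\end{theorem}

The second theorem proves the convergence conjecture of \cite[\S7]{Ku}.

\begin{theorem}\label{thm:B}
At a regular angle, any initial data extends uniquely to compatible wall-crossing data. Over $\mathbb C$, the resulting non-abelianized local system converges under the substitution $T=e^{-1/\hbar}$ for all small $\hbar>0$.
\end{theorem}

Now let $\eta=1/\hbar$, and let $\nabla_\eta=\eta\varphi+\nabla'(\hbar)$ be a connection of rank $K$ with poles in a finite set $D$, where $\nabla'(\hbar)$ is holomorphic in $\hbar$ in a disc about $0$. Let $L$ be the spectral curve of $\varphi$, with sheets $\lambda_i$. We assume the following condition, which strongly GMN curves satisfy.
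\begin{itemize}
\item[(S)] Over $C\setminus D$, the curve $L$ is smooth and its branch points are simple. No difference $\lambda_i-\lambda_j$ with $i\ne j$ is integrable at a point of $D$.
\end{itemize}
Let $\hat g_j\exp(-\eta\int_{x_0}\lambda_j)$ be a formal WKB solution, normalized so that the $j$-th eigencomponent of $\hat g_j(x_0)$ does not depend on $\hbar$. We use the Borel transform $\cB(\sum f_n\hbar^n)=\sum f_nt^n/n!$, for which the Borel sum is $\eta\int e^{-\eta t}\cB f\,dt$.

\begin{theorem}\label{thm:C}
Assume \textup{(S)}. Let $\theta$ be regular, and let $x_0$ be off the Stokes graph. Continue $\hat g_j$ to a point $x$ along any path avoiding the poles and turning points.
\begin{enumerate}
\item If $x$ is off the Stokes graph, then $\cB\hat g_j(x,t)$ continues analytically along $e^{i\theta}\R_{\ge0}$. If $\nabla_\eta$ is also tame, then $e^{-M|t|}\cB\hat g_j(x,t)$ is square integrable on this ray for some $M$. So the Borel sum exists.
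\item For any $x$, the continuations of $\cB\hat g_j(x,t)$ along the two sides of the ray exist. Each extends holomorphically across the ray, except at the points $me^{i\theta}$, where $m$ is the mass of a Stokes tree of some type $(ij)$ ending over $x$.
\item Suppose $\nabla_\eta$ is tame. For all but countably many $\theta$, and for $\Re(\eta e^{i\theta})$ large, the monodromy of $\nabla_\eta$ is the non-abelianization of the Borel sum of the formal WKB monodromy on $L$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are the two assertions of the exact WKB conjecture \cite[\S8]{Ku}. Tameness (Definition~\ref{def:tame}) is a boundedness condition at $D$. It holds if $D=\emptyset$, and at poles with regular semisimple leading term, ramified or not. The closest earlier result in higher rank that we know is due to Nemes \cite{Ne}. It treats curves $\lambda^K=f$, on domains containing infinite sectors free of turning points, where no new Stokes curves occur.

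The proofs rest on three tools.
\begin{enumerate}
\item \emph{Periods.} The phase of a closed tree is the phase of a period \cite{GMN}; see \cite{KT} for cubic differentials. Countability alone follows from this known observation. We bound the complexity of the period linearly in the mass.
\item \emph{O-minimality.} It bounds the number of crossings of two short trajectories, uniformly up to all singular points.
\item \emph{Smoothed Stokes graphs.} We gauge $\nabla_\eta$ to a connection whose off-diagonal part lies on a thickened graph, with estimates independent of the thickness. Solving a Maurer--Cartan equation by integration along flow lines is an idea of Fukaya \cite{F} and Chan--Leung--Ma \cite{CLM}. The Airy parametrix is borrowed from the Riemann--Hilbert method \cite{DZ}.
\end{enumerate}

\begin{remark}
Theorem~\ref{thm:C} does not treat higher turning points. Its growth estimate holds on the ray, and we do not claim it on a strip. The conjecture in \cite{Ku} assumes a condition called WKB-regularity. Our continuation statements need no such condition. For the growth estimate we use tameness in its place, and we do not compare the two.
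\end{remark}

\section{Setup}
\subsection{Spectral data}
Let $D\subset C$ be finite, possibly empty, and let $K\ge2$. Let $L$ be the spectral curve of a point of $\bigoplus_{i=1}^KH^0(C,\cK_C^{\otimes i}(*D))$. We assume that $L$ is reduced. Let $P$ consist of $D$ and the zeros of the discriminant, and put $X=C\setminus P$. Locally on $X$ the sheets are holomorphic $1$-forms $\lambda_1,\dots,\lambda_K$. Put
\[
\lambda_{ij}=\lambda_i-\lambda_j,\qquad \rho=\min_{i\ne j}|\lambda_{ij}|.
\]
Let $\Sigma\to X$ be the covering whose points $(x,ij)$ are the ordered pairs of distinct sheets. We call $(ij)$ the \emph{type}. The forms $\lambda_{ij}$ make $\Sigma$ a translation surface. Its completion adds finitely many \emph{conical points} over $P$, namely the punctures at which $\lambda_{ij}$ is integrable. The letter $A$ denotes large constants, which may change from line to line.

\subsection{Charts}
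Cover $C$ by finitely many coordinate discs $|z|<1$, called \emph{charts}. We require that $z$ extends beyond the closed disc, and that the closed disc meets $P$ at most in its centre. If the centre is in $P$, then $\lambda_i$ has a primitive
\begin{equation}\label{eq:prim}
f_i(z^{1/n})+r_i\log z,
\end{equation}
where $f_i$ is meromorphic with no constant term. Take $0\le\arg z<2\pi$. On the other charts take any primitives, and put $r_i=0$. The differences of the primitives define a function $F$ on the part of $\Sigma$ over the chart. It has three properties.
\begin{itemize}
\item $F(x,ij)+F(x,jk)=F(x,ik)$.
\item $dF=\lambda_{ij}$, except for a jump $\pm2\pi i\,r_{ij}$ across $\arg z=0$, where $r_{ij}=r_i-r_j$.
\item At a conical point, $r_{ij}=0$ and $F\to0$.
\end{itemize}
On an overlap of two charts, the difference of the two functions $F$ takes finitely many values. These values and the numbers $2\pi i\,r_{ij}$ generate a group $\Gamma\subset\mathbb C$, say of rank $r$. The set $\Gamma_n$ of signed sums of at most $n$ generators has $O((1+n)^r)$ elements.

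Fix $\delta>0$ with two properties. First, a connected union of paths of total $\rho$-length $\le2\delta$ lies in one chart. Second, $\arg z$ varies by less than $\pi$ along a concatenation of paths of types with $r_{ij}\neq0$ and of total length $\le\delta$. This is possible because $|dz/z|\le A|\lambda_{ij}|$ for such types.

\section{Trajectory structure}
A \emph{segment of angle $\theta\in\R/2\pi\mathbb Z$} is a path $\gamma$ in $\Sigma$ with $\lambda_{ij}(\dot\gamma)=e^{i\theta}$. It may start or end at a conical point. Its length is called its \emph{mass}, and its projection is a \emph{preStokes curve}. Two preStokes curves through a point of $X$ \emph{overlap} there if they span the same germ of analytic curve. Otherwise they \emph{cross}.

\begin{lemma}\label{lem:cross}
There is a constant $N$, independent of all angles, with the following properties.
\begin{enumerate}
\item Fix a chart and numbers $\theta,\theta',b,b'$. There are at most $N$ triples $(x,ij,kl)$ such that
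\[
\Im e^{-i\theta}F(x,ij)=b,\qquad \Im e^{-i\theta'}F(x,kl)=b',
\]
and the corresponding preStokes curves cross at $x$.
\item Two segments of mass $\le\delta$ cross at no more than $N$ pairs of parameters.
\end{enumerate}
\end{lemma}
\begin{proof}
The structure $\R_{\mathrm{an},\exp}$ is o-minimal, so the fibres of a definable family have a bounded number of connected components \cite{DM}. The functions \eqref{eq:prim} are definable on $0<|z|<1$, $-1<\arg z<2\pi+1$. A crossing is an isolated solution of the two equations. This proves (1). Two segments in (2) which meet lie in one chart, and $\Im e^{-i\theta}F$ takes at most two values on each. So (2) follows from (1), after enlarging $N$.
\end{proof}

\section{Stokes graph}\label{sec:graph}
\begin{definition}
A \emph{path tree} is a finite tree, oriented toward a root, whose edges are rectifiable paths in $\Sigma$, subject to two conditions.
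\begin{enumerate}
\item Each leaf edge starts at a conical point.
\item At an interior vertex, the incoming edges end at $(x,s_0s_1),\dots,(x,s_{l-1}s_l)$, where $l\geq2$ and the sheets $s_a$ are distinct. The outgoing edge starts at $(x,s_0s_l)$.
\end{enumerate}
The tree \emph{ends} at the endpoint of its root edge, and has the type of that point. Its \emph{length} is $\sum_e\int_e|\lambda_{ij}|$, and its \emph{period} is $Z=\sum_e\int_e\lambda_{ij}$.
\end{definition}

Fix any set of conical points, and call them \emph{sources}. The standard choice, always used under (S), consists of the pairs of sheets which meet at a branch point. A segment issuing from a source is an \emph{initial curve}.

\begin{definition}
A \emph{Stokes tree} of angle $\theta$ is a path tree whose leaves are sources and whose edges are segments of angle $\theta$. Only the root edge may be constant. Its length $m>0$ is its \emph{mass}, so $Z=me^{i\theta}$. It is \emph{rigid} if, at each interior vertex, some two incoming edges cross. The \emph{Stokes graph} is the set of points of $X$ over which a Stokes tree ends.
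\end{definition}

\begin{definition}
An \emph{obstruction} is a Stokes tree ending at a conical point, or a collection of Stokes trees ending at $(x,s_1s_2),\dots,(x,s_ls_1)$ with the $s_a$ distinct. Its mass is the total mass. An angle is \emph{regular} if it has no obstruction.
\end{definition}

\begin{remark}\label{rem:rigid}
Suppose that each source joins two sheets of one irreducible component of $L$, as it does under (S). Then all Stokes trees are rigid, except at finitely many angles. To see this, suppose $\lambda_{ij}/\lambda_{jk}$ is a real constant for three distinct sheets of a component. Then one of them is a strict convex combination of the other two. By monodromy, every sheet of the component is such a combination, which fails at a vertex of their convex hull. So overlaps occur only on the finitely many analytic arcs where such a ratio is real. Each arc is a preStokes curve for only finitely many angles.
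\end{remark}

\section{The existence of regular angles}
\subsection{Cutting a tree}
A path tree of length $m$ can be cut, at $O(m)$ interior points of edges, into \emph{pieces} of length $\le\delta$. Indeed, if $m>\delta$, walk backward from the root and always enter the longest incoming subtree. The length behind us drops by a factor at most $K$ at a vertex. So at some point it lies between $\delta/2K$ and $\delta$. Cut there and repeat.

Each piece lies in a chart. Its incoming cut points are its \emph{inputs}. A subtree of a piece is \emph{pure} if it has no input. If a piece has $n\ge1$ inputs, the edges outside the pure subtrees form at most $2n-1$ paths, at whose interior vertices only pure subtrees are attached. We call these paths \emph{chains}.

For a point $q$ of the tree, let $Z(q)$ be the period of the whole subtree ending at $q$. The properties of $F$ and the choice of $\delta$ give the following.
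\begin{itemize}
\item[$(*)$] The quantity $Z-F$ is additive at vertices and vanishes on pure subtrees. On a chain, $r_{ij}$ is constant, and $Z-F$ takes at most two values, which differ by $\pm2\pi i\,r_{ij}$.
\end{itemize}

\begin{lemma}\label{lem:period}
A path tree of length $\le E$ ending at $y$ has period in $F(y)+\Gamma_{A(1+E)}$. A path of length $\le E$ from $y'$ to $y$ has period in $F(y)-F(y')+\Gamma_{A(1+E)}$.
\end{lemma}
\begin{proof}
By $(*)$, each chain and each change of chart contributes at most one generator to $Z-F$. There are $O(1+E)$ of them.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
(1) For an obstruction of mass $m\le E$, the terms $F(y)$ in Lemma~\ref{lem:period} vanish or sum to zero. Hence $me^{i\theta}\in\Gamma_{A(1+E)}$.

(2) In a piece of a rigid Stokes tree, consider a chain, or an oriented path in a pure subtree. At each of its interior vertices it crosses the root edge of a pure subtree. On that edge $\Im e^{-i\theta}F=0$. On our path $\Im e^{-i\theta}F$ takes at most two values, by $(*)$. Since $e^{-i\theta}Z$ strictly increases, the path visits a given point of $\Sigma$ at most twice. By Lemma~\ref{lem:cross}(1), it has at most $4N$ interior vertices.

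So pure subtrees have bounded depth, and hence bounded size. A piece with $n$ inputs therefore has $O(1+n)$ vertices, and the whole tree has $O(1+E)$.

To count the trees, choose the abstract ordered tree, the initial curve at each leaf, and the integer $\lfloor m_e/\delta\rfloor$ for each non-root edge $e$ of mass $m_e$. There are $e^{O(1+E)}$ choices. Then locate the vertices, starting from the leaves. Each incoming edge at a vertex crosses another one. By Lemma~\ref{lem:cross}(2), there are at most $(KN)^K$ choices per vertex. This proves (2).

For the last assertion, let $C$ have genus $\ge2$, let $D=\emptyset$ and $K\geq3$, and let $L$ be generic, with the standard sources. The monodromy group is the symmetric group, so the completion of $\Sigma$ is compact and connected. Exclude countably many angles, so that $\theta$ is regular, $\Sigma$ has no saddle connection of angle $\theta$, and Remark~\ref{rem:rigid} applies. Some arc of an initial curve of type $(23)$, lifted with type $(12)$, is transverse to the flow. The flow is minimal, so there is $m_0$ such that every segment of mass $m_0$ meets this arc twice \cite[\S1]{MT}. Thus every tree extends to two different trees with one more vertex, at a bounded cost in mass. This gives $2^n$ trees of mass $O(n)$. \qed

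\section{Wall-crossing factors and non-abelianization}
\subsection{Definition}
Let $\Lambda_0$ be a commutative ring with non-zero-divisors $T^a$ $(a\ge0)$ such that $T^aT^b=T^{a+b}$ and $\bigcap_{a<b}T^a\Lambda_0=T^b\Lambda_0$. The main example is the Novikov ring. We work modulo $T^E$. Let $\cL$ be a rank one local system on $L|_X$. It defines a local system on $\Sigma$ with stalks $\operatorname{Hom}(\cL_j,\cL_i)$. \emph{Initial data} assigns a flat section $s_l$ to each initial curve $l$. We put $s_l=0$ on the other segments issuing from conical points.

\begin{definition}\label{def:wc}
\emph{Compatible wall-crossing data} consists of a graph of preStokes curves of angle $\theta$, finite in each $\rho$-bounded set, and a section $c$ along each segment of angle $\theta$ lifting an edge. We require the following.
\begin{enumerate}
\item $c(t')=T^{t'-t}c(t)$ for $t\le t'$. At each point of $\Sigma$, endpoints included, $c$ is divisible by a positive power of $T$.
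\item $c(t)=T^ts_l$ on a segment $l$ issuing from a conical point.
\item At each vertex in $X$, the counterclockwise product over the half-edges of the factors $(1+N_{\rm out})(1+N_{\rm in})^{-1}$ is $1$. Here $N_{\rm out}$ and $N_{\rm in}$ are the sums of the sections $c$ over the outgoing and incoming lifts of the half-edge.
\end{enumerate}
We identify data which differ by subdivision or by edges with $c=0$.
\end{definition}

\begin{lemma}\label{lem:unique}
Compatible wall-crossing data is determined by its initial data.
\end{lemma}
\begin{proof}
Put two such data on one graph. Let $v$ be the $T$-adic order of their difference. The $(ij)$ entry of condition 3 reads $c^{\rm out}_{ij}=c^{\rm in}_{ij}+(\text{products of two or more $c$'s})$. By condition 1, the least $v$ on the incoming edges at a vertex is at most the least $v$ on the outgoing ones.

If $v<E$ somewhere, we can therefore travel backward so that $v$ decreases at least at unit speed. Since $v\geq0$, we reach a conical point after finitely many edges. This contradicts condition 2.
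\end{proof}

\subsection{Construction}
Let $\theta$ be regular and $x\in X$. The types of the trees ending over $x$ contain no cycle. So we can number the sheets in such a way that they all have $i<j$. Regard the $c^{\rm in}_{ij}$ with $i<j$ as indeterminates. By induction on $j-i$, condition 3 has a unique solution
\begin{equation}\label{eq:scatter}
c^{\rm out}_{ij}=c^{\rm in}_{ij}+\sum_{l\ge2}\ \sum_{i=s_0<\dots<s_l=j}n_x(s_0,\dots,s_l)\,c^{\rm in}_{s_0s_1}\cdots c^{\rm in}_{s_{l-1}s_l}.
\end{equation}
The integer $n_x(s_0,\dots,s_l)$ can be computed with all other indeterminates set to zero. So it depends only on the cyclic arrangement of the half-curves of types $(s_as_b)$, and it is bounded in terms of $K$. It vanishes if the $l$ incoming curves all overlap, since $c^{\rm out}=c^{\rm in}$ is then a solution.

For a rigid tree $\cT$, let $n_\cT$ be the product of these integers over its vertices. Let $s_\cT$ be obtained by transporting the $s_l$ along the edges and composing them at the vertices. Put
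\begin{equation}\label{eq:treesum}
c(y)=\sum_{\cT\text{ rigid, ending at }y}n_\cT\,s_\cT\,T^{m(\cT)}.
\end{equation}
Modulo $T^E$ this is supported on a finite graph, by Theorem~\ref{thm:A} and Lemma~\ref{lem:cross}. It satisfies \eqref{eq:scatter} by construction. This proves the first part of Theorem~\ref{thm:B}.

\subsection{Convergence}
The \emph{non-abelianization} is defined as in \cite{GMN}. Along a path, transport $\bigoplus\cL_i$ with the twist $T^{\Re\int e^{-i\theta}\lambda_i}$, and insert the factor of condition 3 at each wall. Condition 3 gives homotopy invariance modulo $T^{E-A}$, where $A$ depends only on the homotopy. Letting $E\to\infty$, we obtain a local system on $X$ over the Novikov field.

Let $\cL$ and the $s_l$ be defined over $\mathbb C$. Trivialize $\cL$ over the slit charts. A segment of mass $\le\delta$ winds a bounded number of times around a point of $P$. For an integrable type this holds because $F\sim az^b$ with $b>0$, and $\arg F$ varies by at most $\pi$. For the other types it holds because $|dz/z|\le A|\lambda_{ij}|$. Theorem~\ref{thm:A}(2) now gives $|n_\cT s_\cT|\le e^{A(1+m(\cT))}$.

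Represent a homotopy class by finitely many projected segments, which overlap no wall and avoid the countably many vertices. By Theorem~\ref{thm:A} and Lemma~\ref{lem:cross}, at most $e^{A(1+n)}$ rigid trees of mass $\le n$ end over this path. So the sum $\sigma=\sum|n_\cT s_\cT|\,T^{m(\cT)}$ over these trees is finite for small $T>0$. The matrices $N_{\rm in}$, $N_{\rm out}$ are nilpotent. Hence the expanded ordered product is majorized by $\exp(A'\sigma)$ times the norm of the abelian transport, for some $A'=A'(T)$. This proves Theorem~\ref{thm:B}. The threshold for $T$ is uniform when the transition functions of $\cL^{\pm1}$ and the $s_l$ stay bounded. \qed

\subsection{Canonical initial data}
At a simple branch point there are three initial curves. The equation
\begin{equation}\label{eq:canon}
\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b&1\end{pmatrix}\begin{pmatrix}1&c\\0&1\end{pmatrix}=\begin{pmatrix}0&p\\q&0\end{pmatrix}
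\end{equation}
holds if and only if $pq=-1$, $a=c=p$ and $b=q$. So if $\cL$ has holonomy $-1$ around the branch point, exactly one choice of initial data cancels the local monodromy. We call it \emph{canonical}. Up to sign, each $s_l$ is then the transport of $\cL$ once around the turning point.

\section{Smoothed Stokes graphs}
From now on we assume (S). Replacing $(\varphi,\eta)$ by $(e^{-i\theta}\varphi,e^{i\theta}\eta)$, we take $\theta=0$ unless another angle is named.

\subsection{Statement}
Over $X$ the bundle is the sum of the eigenlines of $\varphi$. Let $\nabla^{\rm ab}$ be the diagonal part of $\nabla'(0)$.

\begin{definition}\label{def:tame}
The connection $\nabla_\eta$ is \emph{tame} if, near $D$, there is a Hermitian metric with orthogonal eigenlines such that:
\begin{enumerate}
\item $|d\log|e||=O(\rho)$ for the $\nabla^{\rm ab}$-flat sections $e$ of the eigenlines;
\item $|\nabla'(\hbar)-\nabla^{\rm ab}|=O(\rho)$, uniformly for small $\hbar$.
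\end{enumerate}
\end{definition}
For example, suppose that a ramified cover and a gauge transformation independent of $\hbar$ give $\nabla_\eta=d+\eta\,a(z,\hbar)z^{-k}dz$. Here $k\ge1$, $a$ is holomorphic, and $a(0,0)$ has distinct eigenvalues. Then $\nabla_\eta$ is tame. Condition 1 alone can always be arranged, since $|dz/z|=O(\rho)$ by (S).

Near a turning point $z=0$, there is a holomorphic frame in which $\varphi$ splits into \emph{blocks} of size $1$ or $2$. By smoothness, the discriminant of a block of size $2$ has a simple zero. So we may take this block to be a scalar plus $\left(\begin{smallmatrix}0&1\\\zeta&0\end{smallmatrix}\right)d\zeta$, for a local coordinate $\zeta$. Let $\Theta$ be the eigenframe given by the vectors $\zeta^{-1/4}(1,\pm\zeta^{1/2})$ in these blocks, and by the original frame in the others.

The connection form of $\nabla^{\rm ab}$ in the frame $\Theta$ is holomorphic on $L$, hence locally exact. After a smooth gauge change of $\nabla^{\rm ab}$ near the turning points, we may assume that $\Theta$ is flat on small fixed discs about them. Fix a metric on $X$ with orthogonal eigenlines. We take $\Theta$ orthonormal on these discs and require condition 1, and also condition 2 in the tame case.

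Put $\bd=\nabla^{\rm ab}+\eta\varphi$. This is a flat connection, and we extend it to endomorphism-valued forms. An off-diagonal form on $X$ is the same as a form on $\Sigma$ with values in a flat line bundle. For large $M$ and small $\epsilon>0$, put
\[
\tau=\min_{|\vartheta|\le\epsilon}\Re(\eta e^{i\vartheta})-3M,\qquad \mathbb H_\epsilon=\{\eta:\tau>0\}.
\]
An \emph{$\epsilon$-segment} is a segment with angle in $[-\epsilon,\epsilon]$. For $\eta\in\mathbb H_\epsilon$, the $\bd$-transport along an $\epsilon$-segment of mass $t$ has norm at most $e^{-(2M+\tau)t}$.

For a $1$-form $\omega$ on $X$, put $\|\omega\|=\sup_\gamma\int|\omega(\dot\gamma)|dt$. The supremum is over projected segments of mass $\le1/M$, of all types and angles. If $\omega$ is defined almost everywhere, we take the infimum over its Borel representatives. This norm controls the local $L^1$ norm. For $2$-forms we use the $L^1$ norm $\|\cdot\|_1$.

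Let $\mu_{ij}(x)$ be the infimum of $E$ and the lengths of the path trees made of $\epsilon$-segments which end at $(x,ij)$. Put $\mu_{ii}=0$. Then $\mu_{ik}\le\mu_{ij}+\mu_{jk}$, and $\mu_{ij}$ grows at most at unit speed along $\epsilon$-segments. A subscript $\mu$ on a norm means that each $(ij)$ entry is first multiplied by $e^{\tau\mu_{ij}}$. Constants in $\lesssim$ do not depend on $\theta,M,\epsilon,\eta,E$.

\begin{proposition}\label{prop:smooth}
Let $X_0\Subset X$ be open and let $E,\kappa_0>0$. There is $M$ with the following property. For small $\epsilon$ and $\eta\in\mathbb H_\epsilon$, there are an endomorphism $G\in W^{1,1}(X_0)$ and a $1$-form $\sA'$, both holomorphic in $\eta$, such that
\[
|G-1|\le\kappa_0,\qquad \|\sA'\|_\mu\lesssim1,\qquad
\nabla_\eta\circ G-G\circ(\bd+\sA')=O(e^{-\tau E})\ \text{ in }L^1(X_0),
\]
uniformly in $\epsilon$ and $\eta$. In the tame case, $M$ is independent of $E$ and $\theta$.
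\end{proposition}
The rest of this section proves the proposition.

\subsection{The homotopy operator}
Let $\psi\ge0$ be smooth, supported in $[-\epsilon,\epsilon]$, with integral $1$. Let $v$ be the vector field on $\Sigma$ with $\lambda_{ij}(v)=e^{i\vartheta}$. Let $U_t$ be the push-forward by its flow, combined with $\bd$-transport. On off-diagonal forms put
\[
h_\vartheta=\int_0^\infty U_t\,\iota_v\,dt,\qquad h=\int\psi(\vartheta)h_\vartheta\,d\vartheta .
\]
Put $h=0$ on diagonal forms. For a $1$-form put $\Pi\omega=\omega-\bd h\omega-h\bd\omega$.

\begin{lemma}\label{lem:h}
Let $\omega,\alpha$ be $1$-forms of finite norm, and let $\Omega$ be an integrable $2$-form.
\begin{enumerate}
\item $\sup|h\omega|\lesssim\|\omega\|$.
\item $\bd h\Omega=\Omega_{\rm off}$, $\ \|h\Omega\|\lesssim\|\Omega\|_1$, and $\|h\Omega\wedge\alpha\|_1\lesssim\|\Omega\|_1\|\alpha\|$. These bounds also hold with $\mu$ on all norms.
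\item If $\bd\omega\in L^1$, then $\|\Pi\omega\|_\mu\lesssim\|\omega\|$ and $\|(\Pi\omega)_{\rm off}\wedge\alpha\|_{1,\mu}\lesssim\|\omega\|\|\alpha\|_\mu$.
\end{enumerate}
The wedge products may be taken in either order. If $\Omega$ is locally bounded on $X$, so is $h\Omega$. The form $(\Pi\omega)_{\rm off}$ in \textup{(3)} is locally bounded.
\end{lemma}
\begin{proof}
We prove the three statements for each $h_\vartheta$ and then average. For (1), cut the backward trajectory into segments of mass $1/M$.

(2) The identity is the fundamental theorem of calculus in a flow box. The flow preserves area. So $h_\vartheta\Omega$ is a superposition of the currents of integration along forward trajectories. Their starting points are weighted by $\Omega$, and their coefficients decay like $e^{-(2M+\tau)t}$. The wedge product of one such current with $\alpha$ has mass $\lesssim\|\alpha\|$.

By the area formula, the integral of $|h_\vartheta\Omega|$ along a test segment is bounded by the weighted number of transverse intersections with these trajectories. This is $\lesssim\|\Omega\|_1$ by Lemma~\ref{lem:cross}(2). The factor $e^{-\tau t}$ absorbs the growth of the weight $e^{\tau\mu}$.

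(3) We may assume that $\omega$ is off-diagonal. Put $f=h_\vartheta\omega$ and $\xi=\omega-h_\vartheta\bd\omega$. Then $\bd\xi=0$ and $\iota_v(\xi-\bd f)=0$. Take a flow box with flat coordinates $(a,b)$ and $v=\partial_a$, and a flat trivialization. There $\xi-\bd f=dq$, where $q$ depends only on $b$.

By Lemma~\ref{lem:cross}, the trajectories of mass $n+1$ issuing from conical points cut a short transversal into $O(n)$ intervals. Each interval can be flowed backward for time $n$, and $q$ extends to the resulting rectangle. At the far end, $f$ and the transverse integral of $\xi$ are bounded, by (1) and (2). So $q$ has oscillation $O(e^{-2Mn})$ on each interval. Thus $q$ is a uniform limit of step functions $q_n$, where $q_{n+1}-q_n$ has variation $O(ne^{-2Mn})$.

It follows that $\xi-\bd f$ is a sum of currents along the trajectories issuing from conical points, with flat coefficients. These coefficients are jumps of $-f$, so they are bounded by $2\sup|f|$ arbitrarily near the conical point. By flatness they are $\lesssim\|\omega\|e^{-(2M+\tau)t}$ at mass $t$, where $\mu\le t$. Now argue as in (2).

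It remains to prove local boundedness. After averaging, the kernel of $h$ is a sum over the $\epsilon$-segments joining two points. A segment of period $w$ contributes at most $(\sup\psi)e^{-2M|w|}/|w|$. Short segments give a locally integrable singularity. A segment is determined by its endpoint and period, so the sum over the others is bounded by Lemma~\ref{lem:period}. The same count applies to $\Pi$.
\end{proof}

\subsection{The Airy parametrix}
Let $l$ be an initial curve of type $(12)$ near a turning point. Put $W=\int_0^z\lambda_{12}$ and $\xi=\eta W$. We use the classical asymptotics of Airy functions \cite[Ch.~11]{O} in the following form. In the frame $\Theta$ there are unimodular matrices $G_\pm(\xi)$ such that $(d+\eta\varphi)\circ G_\pm=G_\pm\circ\bd$ in the block, where $d$ refers to the holomorphic frame, and
\[
G_\pm=1+O(1/\xi)\quad(0\le\pm\arg\xi\le\pi),\qquad G_+=G_-(1+c_le^{-\xi}E_{12}).
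\]
Here $c_l$ is a constant. The matrix $G_+$ of $l$ is the matrix $G_-$ of the next curve. For $|\xi|\le1$, the matrices $\Theta G_\pm$ and their inverses are $O(|\eta|^{1/6})$.

Let $H(\vartheta)=\int_{-\infty}^\vartheta\psi$. On the three sectors $|\arg W|\le\pi/2$ put
\[
G^{\rm Ai}=G_-\bigl(1+H(\arg W)c_le^{-\xi}E_{12}\bigr),\qquad
B^{\rm Ai}=c_le^{-\xi}E_{12}\,\psi(\arg W)\,d\arg W .
\]
These glue smoothly, and $G^{\rm Ai}$ gauges $d+\eta\varphi$ to $\bd+B^{\rm Ai}$. We do this in each block of size $2$.

If $\arg\xi\le0$ and $H\neq0$, then $\Re\xi\ge3M|W|$. The same holds if $\arg\xi\ge0$ and $H\ne1$. Express $G^{\rm Ai}$ through $G_-$ when $\arg\xi\le0$, and through $G_+$ otherwise. For $|\xi|\ge1$ this gives $|G^{\rm Ai}-1|\lesssim\min(1,1/(M|W|))$. Hence $|(\Theta G^{\rm Ai})^{\pm1}|\lesssim|z|^{-1/4}$ on the whole disc.

Let $\chi$ be a fixed cutoff, supported in the discs and equal to $1$ near their centres. Put $G^0=1+\chi(G^{\rm Ai}-1)$ and $B^0=\chi B^{\rm Ai}$. Then $G^0$ gauges $\nabla_\eta$ to $\bd+\sA$, and we write $\sA=B^0+B^1$. The form $B^0$ is a bounded superposition of initial curves. So it obeys the bounds of Lemma~\ref{lem:h}(3), with $1$ in place of $\|\omega\|$. Also $B^0\wedge B^0=0$ and $\bd B^0=d\chi\wedge B^{\rm Ai}$.

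In the tame case we claim that
\begin{equation}\label{eq:kappa}
\kappa:=\|B^1\|+\|\bd B^0\|_{1,\mu}\to0\quad\text{as }M\to\infty,
\end{equation}
uniformly in the other parameters. Where $\chi=1$, the form $B^1$ is a bounded form conjugated by $\Theta G^{\rm Ai}$. Hence $|B^1|\lesssim|z|^{-1/2}|dz|\lesssim|F|^{-2/3}|dF|$ for every type, which contributes $O(M^{-1/3})$. Where $0<\chi<1$, we have $|B^1|\lesssim\rho+|B^{\rm Ai}|$. There $B^{\rm Ai}$ carries a factor $e^{-3M|W|}$, with $|W|$ bounded below. Elsewhere $|B^1|\lesssim\rho$, which contributes $O(1/M)$. This proves the claim.

If $\nabla_\eta$ is not tame, we multiply $B^1$ by a cutoff which vanishes near $D$ and equals $1$ within $\rho$-distance $E$ of $X_0$ and of the discs. Then \eqref{eq:kappa} holds for fixed $E$.

Let $\mathcal F=\bd\sA+\sA\wedge\sA$. It is zero in the tame case. Otherwise it is bounded in $L^1$, and supported at $\rho$-distance $\ge E$ from $X_0$. In both cases $\sA\wedge\sA\in L^1$, since $B^1$ has type $(1,0)$ near $P$.

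The form $B^0$ is not small. The next lemma replaces smallness.

\begin{lemma}\label{lem:nil}
Let $\cK u=h[B^0,u]$ act on bounded off-diagonal endomorphisms, and let $\cK'\Omega=[B^0,h\Omega]$ act on $L^1$, with or without the weight. Both operators have norm $\lesssim1$. Their tenth powers have norm $\lesssim e^{-\delta'M}$ for a fixed $\delta'>0$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:h}. A tenth power is an integral over broken paths, in which $\epsilon$-segments alternate with jumps of type on the support of $B^0$. At least nine consecutive jumps lead from an off-diagonal type to another. Such a jump replaces one index by the other sheet of its block. So the two indices belong to different blocks.

At most eight such jumps occur while the path stays in one disc. Indeed, if the disc and $\epsilon$ are small, the direction of the path stays close to a fixed direction determined by the two blocks. In the block of the first index, $B^0$ is supported on three thin wedges. Separate them by three half-lines transverse to all directions close to the fixed one. Each half-line is crossed at most once. Between two of them, $B^0$ is a multiple of a single $E_{12}$, so the first index jumps at most once. Thus each index jumps at most four times.

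The path must therefore leave a disc, and its mass is at least some $\delta'>0$. Write its decay factor as $e^{-2Mt}=e^{-Mt}e^{-Mt}$. One half bounds each of the ten integrations as before. The other half is at most $e^{-\delta'M}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:smooth}}
We look for $g=1+u$ and $\sA'=sB^0+\beta$ such that
\[
\cE:=\bd g+s\sA g-g\sA'
\]
vanishes, or is small, at $s=1$. Define power series in $s$ without constant term by
\begin{equation}\label{eq:system}
\begin{aligned}
Q&=sB^1(1+u)+s[B^0,u]-u\beta, & u&=-hQ,\\
\Omega&=s\,\bd B^0+s[B^0,\beta]+\beta\wedge\beta,\qquad & \beta&=\Pi Q-h\Omega .
\end{aligned}
\end{equation}
Put $Y=\bd Q+\Omega$. Then $\cE=\bd u+Q-\beta=hY$. The curvature of $\bd+\sA'$ is $\bd\beta+\Omega=Y-\bd hY=Y_{\rm diag}$. Differentiating the definition of $\cE$ gives
\[
\bd\cE+s\sA\wedge\cE+\cE\wedge\sA'=\bigl(s\mathcal F+(s^2-s)\sA\wedge\sA\bigr)g-gY_{\rm diag}.
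\]
Since $\bd\cE=Y-Y_{\rm diag}$, this says
\begin{equation}\label{eq:Y}
(1+s\cK')Y=\bigl(s\mathcal F+(s^2-s)\sA\wedge\sA\bigr)g-sB^1\wedge hY-hY\wedge\beta-uY_{\rm diag}.
\end{equation}

We justify these steps by induction on the power of $s$. Suppose that, for $k<n$, the coefficients $u_k,\beta_k$ and their differentials are locally bounded, and $Q_k,\Omega_k,Y_k$ have finite norm. The Leibniz rule then applies. So $Q_n$, $\bd Q_n$ and $\Omega_n$ are locally bounded, and \eqref{eq:Y} holds in order $n$. Note that $\beta_{\rm diag}\wedge\beta_{\rm diag}=0$. By Lemma~\ref{lem:h}, the norms $\|Q_n\|$, $\|\Omega_n\|_{1,\mu}$ and $\|Y_n\|_1$ are finite. Hence $\bd Q_n=Y_n-\Omega_n\in L^1$, and Lemma~\ref{lem:h} gives the inductive hypothesis for $u_n$ and $\beta_n$.

For convergence, rewrite \eqref{eq:system} as
\begin{align*}
(1+s\cK)u&=-h\bigl(sB^1(1+u)-u\beta\bigr),\\
(1+s\cK')\Omega&=s\,\bd B^0+s[B^0,\Pi Q]+\beta\wedge\beta .
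\end{align*}
By Lemma~\ref{lem:nil}, for large $M$ the operators on the left have inverses of norm $\lesssim1$ on absolutely summable series. Put $a_n=\sum_{k\le n}(\|Q_k\|+\|\Omega_k\|_{1,\mu})$. Estimating $u$, then $Q$, then $\Omega$, we obtain
\[
a_n\lesssim\kappa(1+a_{n-1})+a_{n-1}^2 .
\]
By \eqref{eq:kappa}, $\sup_na_n\lesssim\kappa$ for large $M$. So the series converge at $s=1$, holomorphically in $\eta$, and $\sup|u|+\|\beta\|_\mu\lesssim\kappa$.

The last three terms of \eqref{eq:Y} are operators of norm $\lesssim\kappa$ applied to $Y$. Hence $\sum\|Y_n\|_1<\infty$, and at $s=1$ we get $\|Y\|_1\lesssim\|\mathcal F\|_1$. In the tame case $Y=0$, so $\cE=0$.

In general, repeat the last estimate with the scalar weight $e^{\tau\nu}$, where $\nu$ is the minimum of $E$ and the $\rho$-distance to the support of $\mathcal F$. Lemmas~\ref{lem:h}(2) and \ref{lem:nil} still apply, with no weight on $\alpha$ or $B^0$, because $\nu$ grows at most at unit speed along segments. We get $\cE=O(e^{-\tau E})$ in $L^1(X_0)$. Finally put $G=G^0g$. \qed

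\section{Exact WKB conjecture}
\subsection{Borel transforms}
Let $\cS_E$ be the ring of series whose Borel transform continues to a neighbourhood of $[0,E]$. Let $\cS_E(U)$ be its version with a holomorphic parameter in $U$. Products correspond to convolutions, and the $n$-th convolution power on $[0,E]$ is $O(A^n/n!)$. So these rings are closed under substitution into convergent power series.

Let $H^\infty$ be the algebra of bounded holomorphic functions on $\Re\eta>3M$. The \emph{truncated sum} $\eta\int_0^Ee^{-\eta t}\cB\hat f\,dt$ defines a ring homomorphism $\cS_E\to H^\infty/e^{-E\eta}H^\infty$. A function in the class of this sum is said to \emph{represent} $\hat f$.

\begin{lemma}\label{lem:gevrey}
Let $U$ be a disc. Let $y(z,\eta)$ be a bounded holomorphic vector function on $U\times\{\Re\eta>3M\}$ such that
\[
y\equiv\hbar\bigl(a(z)\partial_zy+p(z,\hbar,y)\bigr)\mod e^{-E\eta}H^\infty .
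\]
Here $p$ is polynomial in $y$, and $a$ and the coefficients of $p$ are bounded and holomorphic for $z\in U$, $|\hbar|<1/M$. Then the unique formal solution $\hat y$ lies in $\cS_E(U)$, and $y$ represents it.
\end{lemma}
\begin{proof}
We use Nagumo norms, as in \cite{CRSS}. An \emph{expansion} of an element $f$ of the quotient Banach algebra consists of scalars $f_n$ and elements $\sr_n(f)$ with $\sr_0=f$ and $\sr_n=f_n+\hbar\sr_{n+1}$. A product has the expansion $\sr_n(fg)=\sum_{k<n}f_k\sr_{n-k}(g)+\sr_n(f)g$. So the equation defines an expansion of $y$ by $y_0=0$ and $\sr_{n+1}(y)=a\partial_z\sr_n(y)+\sr_n(p)$. Its scalars are the coefficients of $\hat y$.

Put $b_n=\sup_z\operatorname{dist}(z,\partial U)^n\max(|y_n|,\|\sr_n(y)\|)$. Cauchy's estimate gives
\[
b_{n+1}\le A(n+1)b_n+\sum_{d\le\deg p}\ \sum_{k_0+\dots+k_d=n}A^{k_0+1}b_{k_1}\cdots b_{k_d}.
\]
Since $\prod k_i!\le n!$, the series $\sum b_nt^n/n!$ is majorized by the analytic solution of an algebraic equation. Hence $b_n\le A^{n+1}n!$.

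Let $\phi_n\in L^2(0,E)$ be the inverse Laplace transform of $\hbar\sr_n(y)$. By Plancherel, $\|\phi_n\|\le A\|\sr_n(y)\|$. Also $\phi_n=y_n+\int_0^t\phi_{n+1}$. So $\phi_0$ is analytic on $[0,E]$, locally uniformly in $z$, and its Taylor series is $\cB\hat y$.
\end{proof}

\subsection{Virtual walls}
Let $\cZ_E(y)$ be the set of periods of path trees of length $<E+1$ ending at $y\in\Sigma$. It is finite by Lemma~\ref{lem:period}. By prolonging the root edge, we regard periods as holomorphic germs with $dZ=\lambda_{ij}$. Then $\cZ_E(y')\subset\cZ_{E+1}(y)$ for $y'$ near $y$.

A type $(ij)$ is \emph{$E$-active} at $x$ if some $Z\in\cZ_E(x,ij)$ has $Z(x)>0$. A point is \emph{$E$-free} if no type is $E$-active there. The curves $Z>0$ resemble the Stokes curves of virtual turning points \cite{HKT}. Most of them are not on the Stokes graph, and we remove them later.

In a holomorphic eigenframe write $\nabla_\eta=d+\eta\varphi+B$. Let $\hat G$ be a formal solution of $d\hat G+\eta[\varphi,\hat G]+B\hat G=0$ with invertible diagonal leading term. Its columns are WKB amplitudes $\hat g_j$. Let $\hat R$ be the matrix with columns $\hat g_j/\hat G_{jj}$. Given a numbering of the sheets, factor $\hat G=\hat\sL\hat\sU$, with $\hat\sL$ lower unipotent and $\hat\sU$ upper triangular. Neither $\hat R$ nor $\hat\sL$ depends on the normalization of $\hat G$. The lower and diagonal parts of the equation are
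\begin{gather}
d\hat\sL+\eta[\varphi,\hat\sL]+\hat\sL(\hat\sL^{-1}B\hat\sL)_{\rm low}=0,\label{eq:L}\\
d\log\hat\sU_{jj}=-(\hat\sL^{-1}B\hat\sL)_{jj},\qquad\text{where}\quad \hat\sU_{jj}=\hat G_{jj}\Delta_j(\hat R).\label{eq:U}
\end{gather}
Here ``low'' is the strictly lower part, and $\Delta_j$ is the ratio of the leading principal minors of sizes $j$ and $j-1$.

\begin{proposition}\label{prop:flag}
Suppose that all $E$-active types at $x$ have $i<j$. Then $\hat\sL\in\cS_E(U)$ for a neighbourhood $U$ of $x$. If $x$ is $E$-free, then $\hat R\in\cS_E(U)$.
\end{proposition}
\begin{proof}
A tree of $\epsilon$-segments ending near $x$ has length bounded below. So its period is bounded away from $0$, with argument in $[-\epsilon,\epsilon]$. Since $\cZ_E$ is finite, for small $U$ and $\epsilon$ we have $\mu_{ij}=E$ on $U$ whenever $i>j$. Thus $\sA'_{\rm low}=O(e^{-\tau E})$ in $L^1(U)$.

Factor $G=\sL\sU$ in Proposition~\ref{prop:smooth}, and write $\bd+\sA'=d+\eta\varphi+\alpha$. Up to $O(e^{-\tau E})$ in $L^1(U)$,
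\begin{equation}\label{eq:LU}
\sL^{-1}(d\sL+\eta[\varphi,\sL])+\sL^{-1}B\sL+(d\sU+\eta[\varphi,\sU])\sU^{-1}=\sU\alpha\sU^{-1}.
\end{equation}
So $\sL$ satisfies \eqref{eq:L} with such an error. In particular $\bar\partial\sL=O(e^{-\tau E})$.

Let $\chi_U$ be a standard cutoff scaled to the disc $U$, and put $\tilde\sL=\frac1{\pi z}*(\sL\,\partial_{\bar z}\chi_U)$. On a smaller disc, $\tilde\sL$ is holomorphic and $|\tilde\sL-1|\le A\sup|\sL-1|$, with $A$ absolute. By the Cauchy--Pompeiu formula, $\tilde\sL-\sL=O(e^{-\tau E})$ in $L^1$ there. Substitute $\tilde\sL$ into $\hbar$ times \eqref{eq:L}. The result is holomorphic, and is $O(e^{-\tau E})$ against test functions. By the mean value property it is $O(e^{-\tau E})$ pointwise.

As $\epsilon\to0$, the domains $\mathbb H_\epsilon$ exhaust $\Re\eta>3M$. By Montel's theorem $\tilde\sL$ has subsequential limits. By Lemma~\ref{lem:gevrey}, $\hat\sL\in\cS_E$ on the smaller disc, and each limit represents it. At an $E$-free point every numbering is allowed, and the first column of $\hat\sL$ is that of $\hat R$.
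\end{proof}

\begin{definition}
An angle $\theta$ is \emph{generic} if:
\begin{itemize}
\item[(G1)] $\Gamma\cap e^{i\theta}\R=\{0\}$;
\item[(G2)] two periods which both have argument $\theta$ along an arc are proportional;
\item[(G3)] at a turning point, no initial curve is tangent to a preStokes curve whose type joins two different blocks.
\end{itemize}
\end{definition}
Only countably many angles are not generic. For (G2), there are countably many pairs $Z,Z'$, and a nonconstant $Z/Z'$ is real on countably many analytic arcs. For (G3), the two tangent directions rotate with $\theta$ at speeds $2/3$ and $1$. By (G1) and Lemma~\ref{lem:period}, a generic angle is regular, and the active types at a point contain no cycle. So Proposition~\ref{prop:flag} then applies at every point, for a suitable numbering.

\begin{proposition}\label{prop:voros}
Let the angle be generic. Continue $\hat g_j$ along a path between $E$-free points $x_0$ and $x$, with $\hat G_{jj}(x_0)=1$. Then $\hat g_j(x)\in\cS_E$. In the tame case it has a representative bounded by $A$ on $\Re\eta>3M$, and hence
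\[
\int_0^Ee^{-6Mt}|\cB\hat g_j(x,t)|^2dt\le A',
\]
where $A,A',M$ do not depend on $E$ or on the angle.
\end{proposition}
\begin{proof}
Take the path to be a fixed finite chain of projected segments. After a small perturbation, we can divide it at $E$-free points $x_k$ into arcs, each lying in a disc of Proposition~\ref{prop:flag}. Use the numbering of that disc on each arc. By \eqref{eq:U},
\begin{equation}\label{eq:voros}
\bigl[\log\hat G_{jj}\bigr]_{x_0}^{x}=-\sum_k\Bigl(\int_{x_k}^{x_{k+1}}(\hat\sL^{-1}B\hat\sL)_{jj}+\bigl[\log\Delta_j(\hat R)\bigr]_{x_k}^{x_{k+1}}\Bigr).
\end{equation}
Every term lies in $\cS_E$. This proves the first claim.

Now put $G$ in place of $\hat G$ on the right side. Average over paths by moving the corners and endpoints independently, with smooth radial densities of very small support. Each point of the path then has a bounded density, so $L^1$ errors control the average. By the diagonal part of \eqref{eq:LU}, the result differs by $O(e^{-\tau E})$ from the average $J_\epsilon(\eta)$ of
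\[
[\log G_{jj}]_{x_0}^x-\int\alpha_{jj}.
\]
The function $J_\epsilon$ is holomorphic. In the tame case it is bounded independently of $E$, $\epsilon$ and the angle, because $\|\sA'\|\lesssim1$.

On the right side we may replace $\sL$ and the normalized columns of $G$ by their holomorphic approximants, with another error $O(e^{-\tau E})$. The logarithms are defined if $\kappa_0$ is small. So a limit $J$ of $J_\epsilon$ represents the average of \eqref{eq:voros}. By the mean value property, this average is $\log\hat G_{jj}(x)$. Multiplying $e^J$ by the bounded representative of the $j$-th column of $\hat R(x)$ gives the required representative. The integral bound is Plancherel's theorem.
\end{proof}

\subsection{The connection formula}
Let the angle be generic. We say that $\hat G$ is \emph{$E$-admissible} if all $\hat G_{jj}$ lie in $\cS_E$ at one $E$-free point. By Proposition~\ref{prop:voros} this then holds at every such point, after any continuation. So the admissible amplitudes span a rank one local system $\cL$ of $\cS_E$-modules on $L|_X$. This is the formal WKB monodromy.

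Let $\eta\to\infty$ along a ray in $\Re\eta>0$. Let $\Lambda_0$ be the ring of germs of functions which are $O(e^{\varepsilon|\eta|})$ for every $\varepsilon>0$, and put $T^a=e^{-a\eta}$. Fix $E$. A point $z$ is \emph{simple} if no period in the sets $\cZ_{E+3}(z,ij)$ vanishes at $z$, and those which are positive at $z$ are proportional.

\begin{proposition}\label{prop:conn}
Let $\hat G$ be $(E+2)$-admissible and let $z$ be simple. Let $G^\pm$ be the sums of $\hat G$ in the directions $\pm\vartheta_0$, truncated at $E+2$, where $\vartheta_0>0$ is small. Then
\[
(G^+)^{-1}G^-(z)\equiv1+\sum_{\cT\text{ rigid, ending over }z}n_\cT s_\cT T^{m(\cT)}\mod T^E,
\]
with the canonical initial data of $\cL$.
\end{proposition}
\begin{proof}
We show that the jumps form compatible wall-crossing data, and then apply Lemma~\ref{lem:unique}. Transport across a small disc loses only a small power of $T$. The margin between $E$ and $E+2$ absorbs these losses.

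\emph{The graph.} By (G2), the points which are not $(E+2)$-free lie on a locally finite graph of preStokes curves, whose points other than vertices are simple. We may assume that $z$ is not a vertex. Near a turning point the periods are $F+\gamma$, for finitely many $\gamma\in\Gamma$. By (G1), only the rays $F>0$ occur there. So the graph is locally finite in $C\setminus D$. Off the graph, the truncated sum of $\hat G$ in direction $0$ solves the equation of $\hat G$ modulo $T^{E+2}$.

\emph{Edges.} Near a simple point of an edge, $G^\pm$ are defined by Proposition~\ref{prop:flag} and \eqref{eq:U}. Just to the left of the edge, no period has argument in $[-\vartheta_0,0]$. So the sum in direction $0$ agrees there with $G^-$. On the right it agrees with $G^+$.

Put $S=(G^+)^{-1}G^-$. Then $dS+\eta[\varphi,S]\equiv0$. For every numbering compatible with the active types, $\hat\sL$ and $\hat\sU_{jj}$ lie in $\cS_{E+2}$, so $S$ is upper unipotent. Therefore $S-1$ involves only compositions of active types. For each such type, the edge lifts to a segment of angle $0$ with the same orientation.

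Moreover, $\cB\hat G$ converges on a disc of locally uniform radius, by the bound on the scalars in the proof of Lemma~\ref{lem:gevrey}. So $S-1$ is divisible by a locally uniform positive power of $T$. This gives condition 1 of Definition~\ref{def:wc}.

\emph{Vertices.} The monodromy of $\nabla_\eta$ around a vertex in $X$ is trivial. Computing it on a small circle gives condition 3.

\emph{Turning points.} Here too the monodromy is trivial. So the product of the factors $S$ around the point equals the formal monodromy, which is block diagonal.

For two different blocks $I,J$, there is one ray for each type in $I\times J$, and these rays have a common tangent. Choose a line through the point tangent to no ray. For a suitable order of the blocks, the rays with $I<J$ lie on one side of it, and those with $I>J$ on the other. The two half-products are block upper and block lower triangular. Since their product is block diagonal, so is each of them.

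Suppose that some ray with $I<J$ has a nonzero coefficient, and take $J-I$ minimal. By (G3), the $(I,J)$ block of the half-product is the matrix of the coefficients of types $I\times J$, multiplied on both sides by invertible matrices. So these coefficients vanish, a contradiction. The case $I>J$ is the same. What remains in each block of size $2$ is \eqref{eq:canon}. This gives condition 2, with the canonical initial data.
\end{proof}

\subsection{From generic angles to regular angles}
\begin{lemma}\label{lem:limit}
Let $0$ be regular. Consider rigid Stokes trees whose angles tend to $0$, whose masses tend to $m$, and whose endpoints tend to $y\in\Sigma$. Then a Stokes tree of angle $0$ and mass $m$ ends at $y$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:A}(2), we may assume that the abstract tree is fixed, and that the initial curves and the edge masses converge. Construct the limit starting from the leaves. By regularity, no subtree of positive limit mass runs into a conical point. A Stokes tree of very small mass has no interior vertex, because initial curves of composable types do not meet near their turning point. So each vertex has an incoming subtree of positive limit mass, and it converges in $X$. Finally contract the edges of limit mass zero. The sheets at a merged vertex are distinct, since there is no cyclic collision.
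\end{proof}

\begin{lemma}\label{lem:V}
Let $V$ be the contour from $E'e^{i\vartheta_0}$ through $0$ to $E'e^{-i\vartheta_0}$, and let $0<E<E'\cos\vartheta_0$. Let $\phi$ be holomorphic near $V$. For finitely many $m>0$, let $\phi_m$ be continuous on the cut $V_m=m+[0,E']e^{i\vartheta_0}$. Suppose that
\[
\int_Ve^{-\eta t}\phi\,dt-\sum_m\int_{V_m}e^{-\eta t}\phi_m\,dt=O(e^{-E\eta})\qquad(\eta\to+\infty).
\]
Then $\phi$ continues to $\{|\arg t|<\vartheta_0,\ \Re t<E\}\setminus\bigcup V_m$. This also holds with holomorphic parameters, if the estimate is uniform.
\end{lemma}
\begin{proof}
Multiply the left side by $e^{\eta w}$ and integrate over $\eta>0$. The result $I_0(w)$ is holomorphic for $\Re w<E$. For $\Re w<0$ it equals the corresponding combination $I(w)$ of Cauchy integrals. So $I-I_0$ vanishes outside $V$. By Plemelj's formula, inside $V$ it continues $\pm2\pi i\phi$.
\end{proof}

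\subsection{Proof of Theorem~\ref{thm:C}}
Let $\theta=0$ be regular, and fix $x\in X$ and $E$. In Steps 1--3, $\eta$ is real and sums are truncated at $E+2$. Number the sheets so that the Stokes trees ending over $x$ have types $i<j$.

Choose a small $\vartheta_0$ and then a small disc $U$ about $x$. By Proposition~\ref{prop:flag}, the sums $R^\pm$ of $\hat R$ in the directions $\pm\vartheta_0$ exist on $U$. By Lemma~\ref{lem:limit} and the finiteness of the sets of periods, we may also assume the following.
\begin{itemize}
\item[$(**)$] Suppose that a rigid tree of angle $|\vartheta|\le\vartheta_0$ and mass $\le E+2$ ends over $U$, with period $Z$. Then $Z(x)$ is the mass of a Stokes tree of angle $0$ and of the same type, ending over $x$.
\end{itemize}
Almost every $z\in U$ is simple for all angles, and all periods at $z$ have generic arguments. Fix such a point $z$.

\emph{Step 1: $\hat\sL\in\cS_E(U)$.} Rotate the direction of summation of $\hat R(z)$ from $\vartheta_0$ to $-\vartheta_0$. By Proposition~\ref{prop:flag}, the sum jumps at only finitely many angles, all generic. By Proposition~\ref{prop:conn} and $(**)$, each jump is right multiplication by an upper triangular matrix. So the lower entries of $Q=(R^+)^{-1}R^-$ are $O(e^{-(E+3/2)\eta})$ at $z$.

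Up to the same error, $Q$ satisfies
\[
dQ+\eta[\varphi,Q]=Q(BR^-)_{\rm diag}-(BR^+)_{\rm diag}Q.
\]
This is a scalar equation for each entry. So the lower entries are $O(e^{-(E+1)\eta})$ on all of $U$. Hence the two sums of $\hat\sL$ agree to this order. Lemma~\ref{lem:V}, with no cuts, gives the claim.

\emph{Step 2: part (1).} Off the Stokes graph every numbering is allowed, so $\hat R\in\cS_E$ there. The Stokes graph has measure zero. So we can use \eqref{eq:voros} with all $x_k$ off the graph. This gives $\hat g_j(x)\in\cS_E$ for every $E$.

In the tame case, choose generic angles tending to $0$ for which $x_0$ and $x$ are $E$-free for all $E$. Only countably many angles are excluded. The bound of Proposition~\ref{prop:voros} is uniform, and $\cB\hat g_j(x,\cdot)$ is holomorphic near $[0,E]$. So the bound passes to the angle $0$. Now let $E\to\infty$.

\emph{Step 3: part (2).} By Steps 1 and 2 and \eqref{eq:U}, after shrinking $U$ we have $\hat\sU_{jj}\in\cS_{E+4}(U)$. For small $\vartheta_0$, our $\hat G$ is therefore $(E+4)$-admissible at every generic angle in $[-\vartheta_0,\vartheta_0]$.

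Each $s_\cT$ is, up to sign, an entry of a formal monodromy matrix based at $x_0$. These entries lie in $\cS_{E+4}$ by Step 2, and they belong to a finitely generated multiplicative group. So for small $\vartheta_0$, their truncated sums do not jump in this range of angles.

Multiply the jumps of Proposition~\ref{prop:conn} at $z$, and transport the result to $x$ as in Step 1. By $(**)$,
\[
g_j^-(x)=g_j^+(x)+\sum_{i,m}e^{-m\eta}\,(s_{i,m}\hat g_i)^+(x)+O(e^{-(E+1)\eta}).
\]
The sum is finite, $s_{i,m}\in\cS_{E+4}$, and $m$ is the mass of a Stokes tree of type $(ij)$ ending over $x$. Here we used that Stokes trees of composable types ending over $x$ join to a Stokes tree.

By Lemma~\ref{lem:V}, the continuation from below extends across $(0,E)$ except at these $m$. For the continuation from above, use the inverse product and cuts pointing downward.

\emph{Step 4: part (3).} Let $0$ be generic, and take a base point which is $E$-free for all $E$. Let $E\to\infty$ in Proposition~\ref{prop:voros}. Then $\hat R$, the generators of the formal monodromy and their inverses have bounded Borel sums on a half-plane. The sum $R$ of $\hat R$ is close to $1$, hence invertible.

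Form the non-abelianization with these sums, the canonical initial data and the full twist $e^{-\eta\int\lambda_i}$. By the proof of Theorem~\ref{thm:B}, its monodromy $\mathsf N$ along a loop converges on a smaller half-plane, and has exponential type there. Let $\mathsf H$ be the monodromy of $\nabla_\eta$ along the same loop. It also has exponential type. By Proposition~\ref{prop:conn}, $\mathsf HR-R\mathsf N=O(e^{-E\eta})$ on the positive axis for every $E$. By the Phragm\'en--Lindel\"of principle, a function of exponential type on a half-plane with this decay vanishes. Hence $\mathsf H=R\mathsf NR^{-1}$. \qed

\end{document}
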